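\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Ot}{\widetilde{O}}
\newcommand{\Lc}{\mathcal{L}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\norm}[1]{\lVert #1\rVert}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}

\title{\bfseries Exact Optimal Transport with Real Costs\\ in Nearly-Linear Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a randomized algorithm that computes an \emph{exactly} optimal transportation plan between two distributions on $n$ points, for arbitrary real costs, with $n^2\log^{O(1)}(nU)$ arithmetic operations and comparisons. Here $U$ is a common denominator of the marginals. Earlier nearly-linear running times grow with the accuracy or with the bit length of the costs, and ours depends on neither. In particular, the assignment problem with real costs can be solved in $\Ot(n^2)$ time. This is optimal up to logarithmic factors and improves on the $O(n^3)$ bound of the Hungarian method.

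The algorithm repeatedly adds approximate dual solutions of sparse random subproblems to a vector of slacks, and it discards an entry of the cost matrix once its slack is large. A log-determinant potential shows that $\Ot(n)$ rounds suffice for any costs.

For arbitrary real marginals, we combine this algorithm with recent algorithms for min-plus products and obtain an exact solution in $O(n^{2.9981})$ time.
\end{abstract}

\section{Introduction}\label{sec:intro}

The input to the \emph{discrete optimal transport problem} consists of probability vectors $r,c\in\R^n_{\ge0}$ and a cost matrix $C\in\R^{n\times n}$. The task is to solve
\begin{equation}\label{eq:OT}
\min_{X\in\mathcal U(r,c)}\ip{C}{X},\qquad
\mathcal U(r,c)=\{X\in\R^{n\times n}_{\ge0}: X\one=r,\ X^T\one=c\}.
\end{equation}
We call the members of $\mathcal U(r,c)$ \emph{plans}. When $r$ and $c$ are uniform, as they are for two empirical measures, \eqref{eq:OT} is the assignment problem.

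Blanchet, Jambulapati, Kent and Sidford \cite{BJKS} showed how to find a plan within an additive $\epsilon$ of optimal in $\Ot(n^2\norm{C}_{\max}/\epsilon)$ time. Van den Brand et al.\ \cite{BLN} later made the dependence on $\norm{C}_{\max}/\epsilon$ polylogarithmic. If no dependence on this ratio is allowed, however, the best bounds have remained essentially cubic: $O(n^3)$ for uniform marginals \cite{Kuhn,EK} and $O(n^3\log n)$ in general \cite{Orlin}. In this paper we remove the dependence while keeping the running time nearly linear in the input size $n^2$.

\subsection{Contributions and Overview}

We prove two results. In both, the costs are arbitrary real numbers, the output is exactly optimal with high probability, and time counts arithmetic operations and comparisons.
\begin{itemize}
\item If $Ur$ and $Uc$ are integral, then \eqref{eq:OT} can be solved in $n^2\log^{O(1)}(nU)$ time (Theorem~\ref{thm:main}). For the assignment problem this is a strongly polynomial bound of $\Ot(n^2)$.
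\item For arbitrary real marginals, \eqref{eq:OT} can be solved in $O(n^{2.9981})$ time (Theorem~\ref{thm:general} and Corollary~\ref{cor:general}).
\end{itemize}
To our knowledge, no bound of the form $O(n^{3-\Omega(1)})$ was known for real costs, even with uniform marginals. We do not obtain nearly-linear time when the costs and the marginals are both arbitrary reals, and that case remains open. Our algorithms are sequential, and we make no claim about parallel depth.

The first algorithm works as follows. Scale the marginals to be integers, and let $X^*$ be an integral optimal plan. We maintain a positive vector $s$, indexed by the entries of $C$ that are still under consideration, for which $\ip{X^*}{s}$ is small. If $s_e$ becomes large, then $X^*_e=0$ and the entry $e$ can be discarded.

To make $s$ grow, we sample $\Ot(n)$ entries, approximately solve the problem on the sample, and add a multiple of the resulting reduced costs to $s$. This barely increases $\ip{X^*}{s}$. Reduced costs outside the sample can be negative, but we show that they have little weight compared to the positive ones. Progress is measured by a potential that involves only $s$ and $X^*$, so the magnitudes of the costs never enter the analysis.

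Section~\ref{sec:prev} discusses earlier work and Section~\ref{sec:prelim} fixes notation. Section~\ref{sec:alg} gives the algorithm and bounds its number of rounds. Section~\ref{sec:ds} implements each round in $\Ot(n)$ amortized time. Section~\ref{sec:general} treats arbitrary marginals.

\section{Previous Work}\label{sec:prev}

Algorithms for \eqref{eq:OT} with general costs fall into two groups, summarized in Table~\ref{tbl}. In the first group, the running time depends on the accuracy. The bound of \cite{BJKS} was found independently by Quanrud \cite{Qua}, and a direct parallel algorithm followed in \cite{JST}. Interior point methods \cite{BLN,CKL} depend only polylogarithmically on the accuracy. They are exact for integer data, at a price that grows with the bit length of the costs.

\begin{table}[t]
\centering
\caption{\textbf{Running times for \eqref{eq:OT}.} Here $W=\norm{C}_{\max}/\epsilon$.}\label{tbl}
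\medskip
\begin{tabular}{|l|l|c|r|}
\hline
Solution & Marginals & Running time & Paper\\ \hline
$\epsilon$-optimal & arbitrary & $\Ot(n^2W)$ & \cite{BJKS,Qua,JST}\\
$\epsilon$-optimal & arbitrary & $n^2\log^{O(1)}(nW)$ & \cite{BLN}\\
exact & uniform & $O(n^3)$ & \cite{Kuhn,EK}\\
exact & arbitrary & $O(n^3\log n)$ & \cite{Orlin}\\ \hline
exact & multiples of $1/U$ & $n^2\log^{O(1)}(nU)$ & \textbf{Theorem~\ref{thm:main}}\\
exact & arbitrary & $O(n^{2.9981})$ & \textbf{Corollary~\ref{cor:general}}\\ \hline
\end{tabular}
\end{table}

The second group consists of strongly polynomial algorithms. Here the cubic barrier was recently broken for two special cases. One is negative cycle detection with real weights, which reduces to the assignment problem. Following Fineman \cite{Fin}, it was solved in $n^{2+o(1)}$ time \cite{LLZ,KS} and then in almost-linear time \cite{HLLZ}. The other is bipartite $b$-matching without costs, which Dadush, Orlin, Sidford and V\'egh \cite{DOSV} solve in matrix multiplication time. Section~\ref{sec:general} uses Orlin's contraction scheme \cite{Orlin} and follows \cite{DOSV} in maintaining a closure under arc insertions.

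Our main algorithm also borrows several ideas. Solving random subproblems and reweighting goes back to Clarkson \cite{Cla}; see \cite{Ass} for matchings. Eliminating variables through approximate dual solutions is due to Tardos \cite{Tar}, and Chubanov \cite{Chu} measures progress by upper bounds on the variables. Our potential is a variant of the barriers of Vaidya \cite{Vai} and of Lee and Sidford \cite{LS}. For flows, dual ascent along cuts appears in \cite{BCK}, and Li \cite{Li} combines it with edge sampling. Lemma~\ref{lem:direct} uses congestion approximators in the manner of Sherman \cite{She}. Section~\ref{sec:ds} follows \cite{BLN} in using expanders to sample edges and to detect large changes over dyadic time windows. The new requirement there is that a query may contain an arbitrary multiple of $C$.

\section{Preliminaries}\label{sec:prelim}

Time counts additions, subtractions, multiplications, divisions, comparisons and random draws. Rounding is done by binary search.

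Until Section~\ref{sec:general} we multiply the marginals by $U$, so that $r$ and $c$ are nonnegative integer vectors with sum $U$. Let $\ell=\lceil\log_2(nU)\rceil$. The notation $\Ot$ hides factors $\ell^{O(1)}$. We assume that $n$ exceeds a large constant and that $\ell\le n$, since otherwise the algorithm of \cite{Orlin} takes $\ell^{O(1)}$ time. ``With high probability'' means with failure probability at most any desired inverse polynomial in $n$.

We regard the entries $e=(i,j)$ as the edges of a complete bipartite graph on a set $V$ of $2n$ vertices. For $y\in\R^V$ let $(By)_{ij}=y_i-y_j$, and let $b_e$ be row $e$ of $B$. Define
\[
\Lc_0=\{By: y\in\R^V\},\qquad \Lc=\{tC+By: t\in\R,\ y\in\R^V\}.
\]
The all-ones matrix lies in $\Lc_0$. A member of $\Lc$ is always stored as a pair $(t,y)$, so each of its entries is available in constant time. We use two facts.
\begin{itemize}
\item[(F1)] Along any closed walk, the alternating sum of $tC+By$ is $t$ times that of $C$.
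\item[(F2)] Every plan $X$ has $\ip{X}{By}=\sum_ir_iy_i-\sum_jc_jy_j$.
\end{itemize}
For the analysis, fix an integral optimal plan $X^*$. By duality there is $s^*\in C+\Lc_0$ with $s^*\ge0$ and $\ip{X^*}{s^*}=0$. By (F2), the algorithm can evaluate $\ip{X^*}{v}$ for $v\in\Lc_0$ without knowing $X^*$.

We write $d^+$ and $d^-$ for the positive and negative parts of $d$, so that $d=d^+-d^-$. For positive weights $a$ on an edge set $H$, let $\norm{d}_a=\sum_{e\in H}a_e|d_e|$. For a vector $w$ and an edge set $W$, let $w(W)=\sum_{e\in W}w_e$.

\section{Solving by Sampling and Growing Slacks}\label{sec:alg}

In this section we give the algorithm and show that it stops after $\Ot(n)$ rounds. Let $\Lambda=\log^{O(1)}n$, with $\Lambda\ge8$, be the parameter of Lemma~\ref{lem:list} below, and set
\[
q=10\ell,\quad \delta=\frac1{100q},\quad K=\Theta(\ell^3\Lambda),\quad \xi=\frac1{100K},\quad \zeta=\Theta(\xi),\quad R=\Theta\Big(\frac{n\ell^2}{\xi}\Big),\quad s_0=\frac{\delta\zeta}{U}.
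\]
The constants in $K$, $1/\zeta$ and $R$ are taken sufficiently large, in that order.

\subsection{Finding a direction on a sparse graph}

If we solved \eqref{eq:OT} exactly on an edge set $H$, the reduced costs $d$ would satisfy $d\ge0$ on $H$ and $\ip{X^*}{d}\le0$. We need only an approximate version of this, which we obtain from the following tool.

\begin{theorem}[See \cite{RST,Peng}]\label{thm:cong}
Let $H$ have positive weights $a$ with ratios $2^{O(\ell)}$. In $\Ot(n+|H|)$ time one can compute a family $\mathcal S$ of vertex sets, with each vertex in $\Ot(1)$ sets, such that the following holds with high probability for some $\alpha=\Ot(1)$. Up to a constant on each component of $H$, every $y\in\R^V$ can be written as $\sum_{S\in\mathcal S}\mu_S\one_S$ with $\sum_S|\mu_S|\,\norm{B\one_S}_a\le\alpha\norm{By}_a$.
\end{theorem}

This is the linear programming dual of the statement that $\mathcal S$ is an $\alpha$-congestion approximator. The cited construction assumes polynomially bounded weights, and the general case reduces to it as follows. By splitting $y$ into level sets, it suffices to treat indicator vectors of cuts. For each of the $O(\ell)$ relevant powers of two $\Gamma$, contract the edges heavier than $\Gamma$ and raise all other weights to at least $\Gamma/n^2$. The family for this graph handles the cuts with weight in $(\Gamma/2,\Gamma]$, and we take the union of these families.

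\begin{lemma}\label{lem:direct}
Let $H$ and $a$ be as in Theorem~\ref{thm:cong}. There is a procedure $\textsc{Direction}(a)$ that takes $\Ot(n+|H|)$ time and with high probability returns $d\in\Lc$ with
\begin{equation}\label{eq:direct}
\ip{X^*}{d}+\norm{d^-}_a\le2\zeta\norm{d}_a .
\end{equation}
The output has one of two types.
\begin{itemize}
\item Type 0: $d\in\Lc_0$, and $\norm{d}_a>0$ or $\ip{X^*}{d}<0$.
\item Type 1: $d\in C+\Lc_0$, and if $\norm{d}_a=0$ then some plan is supported on $H$.
\end{itemize}
\end{lemma}

\begin{proof}
We drop the subscript $a$. Define the convex, positively homogeneous function
\[
g(d)=\ip{X^*}{d}+\norm{d^-}-\zeta\norm{d^+}.
\]
We can evaluate $g(d+v)-g(d)$ whenever $v\in\Lc_0$. Any $d$ with $g(d)\le\zeta\norm d$ satisfies \eqref{eq:direct}, and any $v\in\Lc_0$ with $g(v)<0$ is a valid output of type 0.

First test $v=\pm B\one_S$ for all $S\in\mathcal S$ and for all components $S$ of $H$. If none has $g(v)<0$, then $|\ip{X^*}{B\one_S}|\le\norm{B\one_S}$ for all these sets. In particular, adding a constant to $y$ on a component does not change $g$. Given $d$ and $\varrho>0$, we can now find $v\in\Lc_0$ with
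\begin{equation}\label{eq:local}
g(d+v)\le\min\{g(d+v'):v'\in\Lc_0,\ \norm{v'}\le\varrho\}+\zeta\varrho/2 .
\end{equation}
Indeed, by Theorem~\ref{thm:cong} it suffices to minimize over an $\ell_1$ ball of radius $\alpha\varrho$ in the variables $\mu_S\norm{B\one_S}$. In these variables the subgradients have entries in $[-2,2]$ and take $\Ot(n+|H|)$ time to compute. Entropic mirror descent therefore achieves \eqref{eq:local} in $\Ot(\alpha^2/\zeta^2)=\Ot(1)$ iterations.

Choose $d_0\in C+\Lc_0$ that vanishes on a spanning forest of $H$.

\emph{Case $\norm{d_0}=0$.} Apply \eqref{eq:local} with $d=0$ and $\varrho=1$, and return $v$ if $g(v)<0$. Otherwise $g(v')\ge-\zeta\norm{v'}/2$ on all of $\Lc_0$. Hence $\ip{X^*}{v'}\ge0$ for every $v'\in\Lc_0$ that is nonnegative on $H$. By Farkas' lemma, $H$ supports a plan $X$. Then $\ip{X^*}{d_0}\le\ip{X}{d_0}=0$, and we return $d_0$ with type 1.

\emph{Case $\norm{d_0}>0$.} By (F1), every $d\in C+\Lc_0$ satisfies $\max_H|d_0|\le2n\max_H|d|$, and so
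\begin{equation}\label{eq:floor}
\norm d\ge2^{-O(\ell)}\norm{d_0}.
\end{equation}
Given $d_k$, apply \eqref{eq:local} with $d=d_k$ and $\varrho=\norm{d_k}$. If $g(d_k+v)<g(d_k)-\zeta\varrho/2$, set $d_{k+1}=d_k+v$. Otherwise return $d_k$ with type 1.

To see that this output is valid, suppose that $g(d_k)>\zeta\varrho$. Since $g(s^*)=-\zeta\norm{s^*}$, we have $g(d_k)-g(s^*)>\zeta(\varrho+\norm{s^*})$. The vector $v'=\frac{\varrho}{\varrho+\norm{s^*}}(s^*-d_k)$ lies in $\Lc_0$ and has $\norm{v'}\le\varrho$. Convexity gives $g(d_k+v')<g(d_k)-\zeta\varrho$, so by \eqref{eq:local} we would not have stopped.

It remains to bound the number of steps. Let $k=j+\lceil8/\zeta\rceil$, and suppose that $d_j,\dots,d_{k-1}$ all have norm at least $\norm{d_j}/2$. The function $\norm{d^-}-\zeta\norm{d^+}$ is $1$-Lipschitz and vanishes at $0$, so
\[
g(d_k-d_j)\le g(d_k)-g(d_j)+2\norm{d_j}<0 .
\]
In this event we return $d_k-d_j$ with type 0. Otherwise the norm has halved within $\lceil8/\zeta\rceil$ steps, and we repeat the argument from that iterate. By \eqref{eq:floor} this happens $O(\ell)$ times.
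\end{proof}

\subsection{Sampling}

The algorithm maintains a set $E$ of \emph{live} edges, a vector $s\in\Lc$, and approximations $\sigma_e$ such that
\begin{equation}\label{eq:inv}
s_e\ge s_0,\qquad |s_e-\sigma_e|\le\delta\sigma_e,\qquad \sigma_e\le2R\qquad\text{for all }e\in E.
\end{equation}
For a positive vector $z$ on $E$, define
\[
\kappa_e(z)=(8R/z_e)^q,\qquad L(z)=\sum_{e\in E}\kappa_e(z)\,b_eb_e^T,\qquad \tau_e(z)=\kappa_e(z)\,b_e^T(I+L(z))^{-1}b_e .
\]
Let $G^+$ consist of the live edges, with conductances $\kappa_e(\sigma)$, and of an extra root joined to every vertex by an edge of conductance $1$. Then $\tau_e(\sigma)$ is the leverage score of $e$ in $G^+$, and these scores sum to at most $2n$.

Let $w$ be any vector with $\tau_e(\sigma)+1/n\le w_e\le O(\tau_e(\sigma)+1/n)$ on $E$. Thus $w(E)=O(n)$. A \emph{sample} $H$ contains each $e\in E$ independently with probability $p_e=\min(1,Kw_e)$. Put $\omega_e=w_e/p_e$ on $H$ and $\omega_e=0$ elsewhere, and let $a_e=\omega_e/\sigma_e$. We compare $\norm{\cdot}_a$ with
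\[
\psi(h)=\sum_{e\in E}w_e\min\Big(1,\frac{|h_e|}{\sigma_e}\Big)\qquad\text{and}\qquad \nu(h)=\max_{e\in E}\frac{|h_e|}{\sigma_e}.
\]
Both are subadditive. For a forest $F\subseteq E$, let $\psi_F(h)=\sum_{f\in F}\min(1,|h_f|/\sigma_f)$. Call $F$ \emph{dominating} if the ends of every $e\in E$ are joined in $F$ by a path whose edges $f$ all have $\sigma_f\le2\sigma_e$.

\begin{lemma}\label{lem:forest}
There is a random forest $F\subseteq E$ that is dominating with probability at least $3/4$ and satisfies $\mathbb E\,\psi_F(h)\le\psi(h)$ for all $h$. Consequently,
\begin{equation}\label{eq:dom}
\min(1,\nu(v))\le4\psi(v)\qquad\text{for all }v\in\Lc_0 .
\end{equation}
\end{lemma}

\begin{proof}
Draw a spanning tree of $G^+$ with probability proportional to the product of its conductances, and let $F$ be its set of live edges. Then $\Pr[e\in F]=\tau_e(\sigma)\le w_e$, which gives the bound on the expectation.

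Suppose that the conductance of an edge $f$ is less than $2^{-q}$ times that of $e\in E$. Exchanging $f$ for $e$ is injective on the trees in which $f$ lies on the path between the ends of $e$, and it multiplies their weight by more than $2^q$. These trees therefore have total probability less than $2^{-q}$. There are at most $2n^4$ pairs $(e,f)$, so with probability at least $3/4$ no such event occurs. Then $F$ is dominating, because $\kappa_e(\sigma)\ge4^q$ also rules out the root edges.

If $F$ is dominating and $v\in\Lc_0$, then (F1) gives $\nu(v)\le2\sum_{f\in F}|v_f|/\sigma_f$. Hence $\psi_F(v)\ge\min(1,\nu(v))/2$, and taking expectations proves \eqref{eq:dom}.
\end{proof}

The next lemma is the main estimate. It holds for all $h\in\Lc$ at once, so it applies to directions computed from the sample.

\begin{lemma}\label{lem:sample}
With high probability, every $h\in\Lc$ with $\nu(h^-)\le1$ satisfies
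\[
\max\big\{\psi(h^-)-8\norm{h^-}_a,\ \norm{h^-}_a-8\psi(h^-)\big\}\le O(\ell^3/K)\,\big(\psi(h)+\nu(h^-)\big).
\]
\end{lemma}

\begin{proof}
Split $E$ into the $O(\ell)$ classes $E_k=\{e:2^k\le\sigma_e<2^{k+1}\}$. For a dominating forest $F$, let $F_k=\{f\in F:\sigma_f<2^{k+2}\}$. This forest joins the ends of every edge of $E_k$.

\emph{A union bound.} Fix a dominating $F$. Call $W$ a \emph{test set of order $j$} if $W=\{e\in E_k:h'_e<\beta\}$ for some $k$, some $\beta\in\R$, and some $h'\in\Lc$ that vanishes on $F_k$ outside a set $Z$ of $j$ edges. Given $k$ and $Z$, (F1) shows that each $h'_e-\beta$ with $e\in E_k$ is a fixed linear form in the $j+2$ variables $t$, $\beta$ and $(h'_f)_{f\in Z}$. At most $n^2$ such forms have $n^{O(j+1)}$ sign patterns, and there are at most $(2n)^j$ choices of $Z$. So there are $n^{O(j+1)}$ test sets of order $j$.

The variables $\omega_e$ are independent with means $w_e$, and each is either constant or takes values in $\{0,1/K\}$. By Bernstein's inequality and a union bound, with high probability $\omega(E)=O(n)$ and
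\begin{equation}\label{eq:test}
|\omega(W)-w(W)|\le w(W)/2+O\big((j+1)\ell/K\big)
\end{equation}
for all $j$ and all test sets $W$ of order $j$. In this event, say that the sample is \emph{good for $F$}.

Now draw $F$ as in Lemma~\ref{lem:forest}, independently of the sample. By Markov's inequality, with high probability the sample has the following property: with probability at least $1/2$ over $F$, the forest is dominating and the sample is good for it. Fix such a sample. For each $h$, another use of Markov's inequality gives a dominating $F$ for which the sample is good and $\psi_F(h)\le4\psi(h)$.

\emph{Approximating level sets.} Fix $h$ and this $F$. For $\lambda\in(0,1]$, let $N_\lambda=\{e\in E:h_e<-\lambda\sigma_e\}$. Fix $k$ and put $\mu=\lambda2^k/8$. Root each tree of $F_k$, and give each edge $f$ length $|h_f|$. Partition $\R$ into intervals of length $\mu$ with a uniformly random offset. Let $Z$ contain the edges of $F_k$ whose two ends have depths in different intervals. Then
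\[
\Pr[f\in Z]=\min(1,|h_f|/\mu)\le(32/\lambda)\min(1,|h_f|/\sigma_f),
\]
so some offset gives $|Z|\le128\,\psi(h)/\lambda$.

In each tree of $F_k\setminus Z$, every vertex is within distance $\mu$ of the top vertex. Hence there is $y$ with $\norm y_\infty\le\mu$ such that $h'=h-By$ vanishes on $F_k\setminus Z$. Since $|h'_e-h_e|\le\lambda2^k/4$ for all $e$, the test set $W=\{e\in E_k:h'_e<-\frac34\lambda2^k\}$ satisfies
\[
N_\lambda\cap E_k\subseteq W\subseteq N_{\lambda/4}\cap E_k .
\]
Applying \eqref{eq:test} and summing over $k$ gives
\begin{equation}\label{eq:level}
\max\big\{w(N_\lambda)-2\omega(N_{\lambda/4}),\ \omega(N_\lambda)-2w(N_{\lambda/4})\big\}\le O(\ell^2/K)\,\big(\psi(h)/\lambda+1\big).
\end{equation}

\emph{Integration.} Let $\theta=\nu(h^-)$, which we may assume is positive. We have
\[
\psi(h^-)=\int_0^\theta w(N_\lambda)\,d\lambda,\qquad \norm{h^-}_a=\int_0^\theta\omega(N_\lambda)\,d\lambda .
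\]
The range $\lambda\le\theta/(nK)$ contributes $O(\theta/K)$ to each integral. On the remaining range we integrate \eqref{eq:level} and use $\ln(nK)=O(\ell)$.
\end{proof}

A sample can contain an edge on which $|h_e|$ is unusually large, and this would force a short step. The next lemma shows that most samples avoid the problem.

\begin{lemma}\label{lem:outlier}
With probability at least $0.9$, every $h\in\Lc$ with $\norm h_a\ge1/2$ has $\psi(h)\ge\xi$.
\end{lemma}

\begin{proof}
For each of the finitely many samples for which the claim fails, fix a counterexample $h=tC+By$. Let $h^*$ be one of these with the largest $|t|$. Then each of the chosen counterexamples has the form $h=\beta h^*+v$, where $|\beta|\le1$, $v\in\Lc_0$ and $\psi(v)\le2\xi$.

The vector $h^*$ does not depend on the sample. The probability that $H$ contains an edge with $|h^*_e|\ge\sigma_e$ is at most $K\psi(h^*)\le0.01$. The probability that $\sum_e\omega_e\min(1,|h^*_e|/\sigma_e)$ exceeds $100\xi$ is also at most $0.01$. Outside these two events, $\norm{h^*}_a\le100\xi$.

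By \eqref{eq:dom}, $\nu(v)\le8\xi$. If the conclusion of Lemma~\ref{lem:sample} holds, then applying it to $\pm v$ gives $\norm v_a=O(\xi)$. So with probability at least $0.9$, every chosen counterexample has $\norm h_a=O(\xi)<1/2$. The claim cannot fail for such a sample.
\end{proof}

\subsection{The algorithm}

Step lengths are controlled by a procedure $\textsc{Scan}(d)$. It selects each live edge independently with probability $p=\Theta(\log n)/n$. It lets $\lambda(d)$ be the $\lceil2pn\rceil$-th largest ratio $|d_e|/\sigma_e$ among the selected edges, or $0$ if there are too few. It then returns
\[
\rho(d)=\max\{\Lambda\lambda(d),\ \nu(d^-)\}.
\]
If $\nu(d^-)>\Lambda\lambda(d)$, it also returns the first edge that attains $\nu(d^-)$. We set $\lambda(0)=\rho(0)=0$. Chernoff bounds for the $n$ and the $4n$ largest ratios show that, with high probability,
\begin{equation}\label{eq:scan}
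\text{at most $4n$ ratios exceed $\lambda(d)$, and if $\lambda(d)>0$ then at least $n$ ratios are at least $\lambda(d)$.}
\end{equation}

Initially all edges are live and $s_e=\sigma_e=s_0$. We repeat the following round at most $R$ times.
\begin{enumerate}
\item Draw a sample $H$ with weights $a$. Let $d^1=\textsc{Direction}(a)$, run $\textsc{Scan}(d^1)$, and put $a'=a$.
\item Choose a second direction.
\begin{enumerate}
\item If $d^1$ has type 0, let $d^2=0$.
\item If $d^1$ has type 1 and the scan returned no edge, let $d^2=d^1$.
\item If $d^1$ has type 1 and the scan returned an edge $e_0$, increase $a'_{e_0}$ by $1/\sigma_{e_0}$. Let $d^2=\textsc{Direction}(a')$ and run $\textsc{Scan}(d^2)$. If $d^2$ has type 0, reset $d^1=0$.
\end{enumerate}
\item Let $M=\max\{\rho(d^1),\rho(d^2),\norm{d^1}_a,\norm{d^2}_{a'}\}$. If $M=0$, return a plan supported on $H$.
\item Let $h^i=d^i/M$, and update $s\leftarrow s+\frac\delta2(h^1+h^2)+s_0\one\one^T$.
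\item Restore \eqref{eq:inv} by updating $\sigma$ and deleting edges. Only edges with $s_e>2R$ may be deleted.
\end{enumerate}
In every case $h^1-h^2\in\Lc_0$. Step 2(c) handles an unsampled edge $e_0$ on which $d^1$ is very negative. Such an edge forces a short step. But if $d^2$ corrects it, then $h^1-h^2$ is large on $e_0$, and \eqref{eq:dom} shows that the step still makes progress.

\begin{lemma}\label{lem:rounds}
With high probability, the algorithm returns an optimal plan within $R$ rounds. Moreover, the total variation of $\ln\min(s_e,8R)$ while $e$ is live, summed over all $e$, is $\Ot(n^2)$.
\end{lemma}

\begin{proof}
With high probability, \eqref{eq:scan} and the conclusions of Lemmas~\ref{lem:direct} and~\ref{lem:sample} hold in every round, and we assume that they do. For a round with $M>0$, put
\[
\Psi=\psi(h^1)+\psi(h^2),\quad \Psi^-=\psi((h^1)^-)+\psi((h^2)^-),\quad J=\norm{(h^1)^-}_a+\norm{(h^2)^-}_{a'} .
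\]

\emph{Correctness.} Since $h^i\ge-\sigma$ on $E$, step 4 keeps $s\ge s_0$ on $E$. By \eqref{eq:direct}, the change in $\ip{X^*}{s}$ during a round satisfies
\begin{equation}\label{eq:gap}
\Delta\ip{X^*}{s}\le\tfrac\delta2(4\zeta-J)+Us_0=3\delta\zeta-\delta J/2 .
\end{equation}
Thus $\ip{X^*}{s}\le\delta\zeta(3R+1)\le R$ throughout. While the support of $X^*$ is live, integrality gives $s_e\le R$ on that support. By induction, none of its edges is ever deleted.

A direction of type 0 has positive norm or a negative entry on the support of $X^*$, so it forces $M>0$. Hence, if $M=0$, then $d^1$ has type 1, vanishes on $H$, and is nonnegative on $E$. By Lemma~\ref{lem:direct} there is a plan supported on $H$. Any such plan $X$ is optimal, because $\ip{C}{X-X^*}=\ip{d^1}{X-X^*}\le0$.

\emph{The largest negative entry.} Let $\rho_i=\rho(d^i)/M\le1$. We claim that
\begin{equation}\label{eq:theta}
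\max(\rho_1,\rho_2)\le2\Lambda(\Psi+J).
\end{equation}
Put $\bar\nu=\min(1,\nu(h^1-h^2))$. By \eqref{eq:dom}, $\bar\nu\le4\Psi$. If $\rho(d^i)=\Lambda\lambda(d^i)$, then \eqref{eq:scan} and $w_e\ge1/n$ give $\rho_i\le\Lambda\Psi$. Otherwise $\rho_i=\nu((h^i)^-)$. For $i=1$ this value is attained at the edge $e_0$ returned by the scan, and
\[
\rho_1\le\bar\nu+(h^2_{e_0})^-/\sigma_{e_0}\le4\Psi+J .
\]
For $i=2$ the triangle inequality gives $\rho_2\le\rho_1+\bar\nu$. This proves \eqref{eq:theta}.

\emph{A typical round.} We claim that $\Psi+J\ge\xi$ whenever the conclusion of Lemma~\ref{lem:outlier} holds. If some $\rho_i$ equals $1$, this follows from \eqref{eq:theta}. If some $\norm{h^i}_a$ is at least $1/2$, it follows from that lemma. By the definition of $M$, the only other possibility is that step 2(c) occurred and $|h^2_{e_0}|\ge\sigma_{e_0}/2$. If $h^2_{e_0}$ is negative, then $J\ge1/2$. If it is positive, then $h^1_{e_0}\le0$ gives $\bar\nu\ge1/2$, and so $\Psi\ge1/8$.

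\emph{The potential.} Define
\[
\Phi(E,z)=\ln\det(I+L(z))+\frac1n\sum_{e\in E}\ln\kappa_e(z),\qquad\text{so that}\qquad -\frac{\partial\Phi}{\partial z_e}=\frac{q\,(\tau_e(z)+1/n)}{z_e}.
\]
Let $s$ be the vector at the start of the round. Let $\hat s=s+\frac\delta2\sum_i\min(h^i,\sigma)$, where the minimum is entrywise. On the segment from $s$ to $\hat s$ we have $|z_e-\sigma_e|\le2\delta\sigma_e$. Since $q\delta=1/100$, all conductances on this segment are within a constant factor of their values at $\sigma$. Hence $-\partial\Phi/\partial z_e=\Theta(qw_e/\sigma_e)$ there.

The state at the end of the round is obtained from $(E,\hat s)$ by deleting edges and then increasing coordinates. Neither operation increases $\Phi$, since $\kappa_e(\hat s)\ge1$. Integrating along the segment therefore gives
\[
\Delta\Phi\le-\gamma_1\Psi+\gamma_2\Psi^-
\]
for absolute constants $\gamma_1,\gamma_2>0$. Lemma~\ref{lem:sample} and \eqref{eq:theta} give $\Psi^-\le8J+O(\ell^3\Lambda/K)(\Psi+J)$. By the choice of $K$,
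\[
\gamma_2\Psi^-\le8\gamma_2J+\tfrac{\gamma_1}2(\Psi+J).
\]
Let $A=16\gamma_2+2\gamma_1$ and $\Upsilon=\Phi(E,s)+(A/\delta)\ip{X^*}{s}$. Together with \eqref{eq:gap}, we obtain
\[
\Delta\Upsilon\le-\tfrac{\gamma_1}2(\Psi+J)+3A\zeta .
\]
We always have $\Upsilon\ge0$, and initially $\Upsilon=O(nq\ln(R/s_0))=O(n\ell^2)$. Choose $\zeta\le\gamma_1\xi/(24A)$. Summing over the rounds gives
\begin{equation}\label{eq:total}
\sum(\Psi+J)\le O(n\ell^2)+\xi R/4 .
\end{equation}
In each round, the conclusion of Lemma~\ref{lem:outlier} holds with probability at least $0.9$, conditioned on the past. Except with exponentially small probability, $R$ rounds with $M>0$ would therefore give $\sum(\Psi+J)\ge\xi R/2$. This contradicts \eqref{eq:total}, by the choice of $R$.

\emph{Variation.} Since $w_e\ge1/n$, the decreases of $\ln s_e$ in one round sum to $O(n\Psi)$. By \eqref{eq:total}, all decreases sum to $O(n^2\ell^2)$. For each edge, the total increase exceeds the total decrease by at most $\ln(8R/s_0)=O(\ell)$.
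\end{proof}

\section{Implementing the Rounds by Expander Decomposition}\label{sec:ds}

In this section we implement the sampling, the scans and step 5 without reading all live edges in each round. A \emph{$\varphi$-expander} is an unweighted graph with conductance at least $\varphi$, in the sense of Cheeger's inequality. We use two known results.

\begin{theorem}[See \cite{BBG}, building on \cite{SW}]\label{thm:exp}
For some $\varphi=1/\log^{O(1)}n$, the edges of a graph on $O(n)$ vertices can be kept partitioned into $\varphi$-expanders with $\Ot(n)$ vertices in total, under edge insertions and deletions, in $\Ot(1)$ amortized time per update. The guarantee holds with high probability against an adaptive adversary.
\end{theorem}

\begin{theorem}[See \cite{SS,Tro}]\label{thm:ss}
Consider a connected graph with $O(n)$ vertices, $m$ edges and weight ratios $2^{\Ot(1)}$. The following hold with high probability.
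\begin{enumerate}
\item[(a)] Keep each edge independently with probability at least $\min(1,\Theta(\log n)\tau_e)$, where $\tau_e$ is its leverage score, and divide its weight by that probability. The resulting Laplacian is spectrally within a factor $2$ of the original.
\item[(b)] After $\Ot(m)$ preprocessing time, every effective resistance can be estimated within a factor $2$ in $\Ot(1)$ time.
\end{enumerate}
\end{theorem}

Below, an \emph{update} is the deletion of a live edge or a change to one $\sigma_e$.

\begin{lemma}\label{lem:draw}
With $\Ot(n^2)$ preprocessing time and $\Ot(1)$ amortized time per update, a sample and its weights can be drawn in $\Ot(n)$ time, with high probability.
\end{lemma}

\begin{proof}
Group the live edges into $O(\ell^2)$ classes in which $\kappa_e(\sigma)$ varies by a factor of at most $2$, and apply Theorem~\ref{thm:exp} to each class. By Cheeger's inequality and Rayleigh monotonicity, an edge $e=(i,j)$ satisfies $\tau_e(\sigma)\le4\varphi^{-2}(1/\deg i+1/\deg j)$, where the degrees are taken in its expander.

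Let $K'=\Theta(K\varphi^{-2})$ be sufficiently large. Let each vertex $v$ of each expander select each incident edge with probability $\min(1,K'/\deg v)$. In addition, select each live edge with probability $\min(1,K'/n)$. By skipping geometrically distributed numbers of edges, this takes $\Ot(n)$ time. The edges are selected independently, with known probabilities.

One such selection, together with the root edges, sparsifies $G^+$ by Theorem~\ref{thm:ss}(a). Part (b), applied to the sparsifier, then defines a valid vector $w$ whose entries can be evaluated in $\Ot(1)$ time each. A second, independent selection contains each $e$ with probability at least $p_e$. Rejection sampling reduces this probability to exactly $p_e$.
\end{proof}

The remaining steps use queries of the form
\[
\textsc{List}(d,\lambda)=\{e\in E:|d_e|>\lambda\sigma_e\},\qquad d\in\Lc,\ \lambda\ge0 .
\]
The vector $d=tC+By$ can be small even though both of its terms are huge. We deal with this by placing each edge on a short random closed walk and applying (F1).

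\begin{lemma}\label{lem:list}
There are a parameter $\Lambda=\log^{O(1)}n$ and a data structure with the following guarantee. For any fixed sequence of $n^{O(1)}$ operations, of which $u$ are updates, with probability at least $0.9$ it answers all queries correctly in total time
\[
\Ot\Big(n^2+u+\sum_{\text{queries }(d,\lambda)}\big(n+|\textsc{List}(d,\lambda/\Lambda)|\big)\Big).
\]
\end{lemma}

\begin{proof}
We treat each of the $O(\ell)$ classes $2^k\le\sigma_e<2^{k+1}$ separately. A change of $\sigma_e$ is a deletion followed by the insertion of a new edge. Within a class, it suffices to produce a set of \emph{candidates} that contains every edge with $|d_e|>\lambda':=\lambda2^k$, and then to test each candidate.

\emph{Building one piece.} Let $G$ be a $\varphi$-expander with $m$ edges. Let $P$ be its lazy random walk, with stationary distribution $\pi$. For some $T=O(\varphi^{-2}\log n)$ we have $P^T(v,o)\ge\pi(o)/2$ for all $v,o$. Draw a root $o$ from $\pi$. For each vertex $v$, draw a $T$-step lazy walk $Q_v$ from $v$, conditioned to end at $o$. This takes $\Ot(m)$ time in total, using the vectors $P^i(\cdot,o)$ for $i\le T$.

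Each edge $e=(i,j)$ forms a closed walk with $Q_i$ and $Q_j$, of length at most $2T+1$. Compute the alternating sum $\Gamma_e$ of $C$ along this walk, and sort the edges by $|\Gamma_e|$.

If $v$ is drawn from $\pi$, then the law of $Q_v$ is at most twice that of a stationary lazy walk. Hence $Q_v$ contains a given edge $f$ with probability at most $T/m$. Since $\pi(v)=\deg v/(2m)$,
\begin{equation}\label{eq:load}
\mathbb E\sum_{v:\,f\in Q_v}\deg v\le2T .
\end{equation}

\emph{Deletions.} When an original edge $f$ of the piece is deleted, remove $f$ and every vertex $v$ with $f\in Q_v$. The other edges at these vertices are \emph{evicted} and reinserted elsewhere. An eviction is not a deletion and causes no further removals. By \eqref{eq:load}, a deletion evicts at most $2T$ edges from the piece in expectation. The closed walk of each remaining edge consists of undeleted edges.

\emph{Queries.} Let $d=tC+By$. Mark each remaining vertex $v$ for which $Q_v$ contains an edge $f$ with $|d_f|>\lambda'/(4T)$. The candidates are the remaining edges at marked vertices, together with the remaining edges that have $|t\Gamma_e|>\lambda'/2$. The latter form a prefix of the sorted list. By (F1), every other remaining edge has $|d_e|\le\lambda'/2+2T\cdot\lambda'/(4T)=\lambda'$. The time is $\Ot(1)$ per vertex and per candidate.

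The closed walk of every candidate contains an undeleted edge $f$ with $|d_f|>\lambda'/(4T+2)$. Such an edge belongs to $\textsc{List}(d,\lambda/\Lambda)$ for $\Lambda=8T+4$. This set does not depend on the walks. By \eqref{eq:load}, each of its members in the piece accounts for at most $2T+1$ candidates in expectation.

\emph{Combining pieces.} Inserted and evicted edges wait in a buffer, and the pieces are arranged in levels like the digits of a binary counter. Before the $i$-th query, let $2^j$ be the largest power of two dividing $i$. Collect the edges in the buffer and in the levels below $j$, and discard those levels. Partition the collected edges by Theorem~\ref{thm:exp}, and build level $j$ from the resulting expanders with fresh randomness.

There are $O(\log n)$ levels. So the pieces have $\Ot(n)$ vertices in total, and at any time each edge is an original edge of $O(\log n)$ pieces. Each insertion or eviction makes an edge take part in $O(\log n)$ constructions. As long as the decompositions succeed, the expected total time is therefore as claimed, and Markov's inequality completes the proof.
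\end{proof}

We can now prove our main result.

\begin{theorem}\label{thm:main}
Consider an instance of \eqref{eq:OT} with real costs and with marginals that are multiples of $1/U$. There is an algorithm that, with high probability, computes an exactly optimal plan in time
\[
n^2\log^{O(1)}(nU).
\]
The entries of the plan are multiples of $1/U$.
\end{theorem}

\begin{proof}
Run the algorithm of Section~\ref{sec:alg}. It has at most $R=\Ot(n)$ rounds. By Lemmas~\ref{lem:direct} and~\ref{lem:draw}, the sample and the directions take $\Ot(n)$ time per round. To implement $\textsc{Scan}(d)$, compute $\lambda(d)$ and inspect $\textsc{List}(d,\Lambda\lambda(d))$. By \eqref{eq:scan}, this query contributes $\Ot(n)$ to the bound of Lemma~\ref{lem:list}.

Step 5 is implemented as follows. Let $s^{(k)}$ be the vector $s$ after round $k$, and let $\beta=\delta/(4\log_2R+4)$. In round $k$, call $\textsc{List}(s^{(k)}-s^{(k-2^j)},\beta)$ for every $j$ such that $2^j$ divides $k$. Then delete each listed edge that has $s_e>2R$. For each other listed edge, reset $\sigma_e$ to an $O(\ell)$-bit number in $[(1-\delta/4)s_e,\,s_e]$.

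The time since the last reset of an edge splits into at most $2\log_2R+2$ dyadic intervals, and over each of them $s_e$ changed by at most $\beta\sigma_e$. So \eqref{eq:inv} holds.

If $e\in\textsc{List}(s^{(k)}-s^{(k-2^j)},\beta/\Lambda)$, then $\ln\min(s_e,8R)$ has variation $\Omega(\beta/\Lambda)$ over the corresponding interval, because $\sigma_e=\Theta(s_e^{(k-1)})$. For fixed $j$, these intervals are disjoint. By Lemma~\ref{lem:rounds}, the sizes of all these sets sum to $\Ot(n^2)$. This also bounds the number of updates.

The answer to a query is uniquely determined, and we return it in sorted order. So the sequence of operations does not depend on the randomness inside Lemma~\ref{lem:list}. After fixing all other random choices, we may apply that lemma, which gives total time $\Ot(n^2)$.

The plan in step 3 is found by one integral maximum flow computation on $\Ot(n)$ arcs, in $\Ot(n^{3/2})$ time \cite{GR}. Thus one run returns an optimal plan in $\Ot(n^2)$ time with probability at least $0.8$. We make $O(\log n)$ runs with this time limit and keep the cheapest plan found.
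\end{proof}

For rational input, all numbers in the algorithm can be kept to polynomial bit length. The resistance estimates and the mirror descent use only the marginals, $w$, $\sigma$ and signs, and they tolerate rounding. Each direction is therefore a combination of $1$ and the entries of $C$ with coefficients of polynomial length, and $s$ is a sum of $O(R)$ normalized directions and constants. Taking $U=n$ gives the following.

\begin{corollary}
The $n\times n$ assignment problem with real costs has a randomized strongly polynomial algorithm that takes $n^2\log^{O(1)}n$ time.
\end{corollary}

\section{Solving Arbitrary Marginals by Min-Plus Products}\label{sec:general}

In this section, $r$ and $c$ are arbitrary real probability vectors and $\Ot$ hides powers of $\log n$. We reduce \eqref{eq:OT} to instances of Theorem~\ref{thm:main} with $O(n)$ vertices in total, and to min-plus products $(A\star A')_{ij}=\min_k(A_{ik}+A'_{kj})$.

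\begin{theorem}\label{thm:general}
Suppose that the min-plus product of two real $z\times z$ matrices can be computed in time $\mathcal T(z)$, with failure probability inverse polynomial in $n$, where $4\le z\le n$. Then, with high probability, \eqref{eq:OT} can be solved exactly in time
\[
\Ot(n^2)+O\big(nz^2+(n/z)^3\,\mathcal T(z)\big).
\]
\end{theorem}

\begin{proof}
Shift the costs so that $C\ge0$. Form the complete digraph on the $N=2n$ vertices. The arc from row $i$ to column $j$ has cost $C_{ij}$, and every other arc has cost $\norm{C}_{\max}+1$. With supplies $b=(r,-c)$, the optimal uncapacitated flows are exactly the optimal plans. Let $D$ be the matrix of shortest-path distances. The dual problem is
\[
\max\{-b^Ty:\ y_w-y_v\le D_{vw}\text{ for all }v,w\}.
\]
We add arcs and change $b$ in phases, preserving the set of optimal dual solutions, until $b=0$. At that point every feasible $y$ is optimal, so any row of $D$ is an optimal dual solution.

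\emph{One phase.} Let $u=\norm b_\infty/N^{10}$. Round each $b_v$ toward zero to a multiple of $u$, and restore the sum to zero at a vertex with the largest $|b_v|$. The resulting vector $b'$ satisfies $\norm{b-b'}_1\le2Nu$. Call $v$ \emph{active} if $b'_v\ne0$, which implies $|b_v|\ge u$. Apply Theorem~\ref{thm:main} to the active vertices, with costs $D$ and $U=N^{O(1)}$, padding with zero marginals. By the triangle inequality, this gives an optimal flow $x'$ for $b'$ in the complete digraph with costs $D$.

Call an arc \emph{abundant} if $x'_{vw}>2Nu$. Let $x$ be an optimal flow for $b$, and decompose $x-x'$ conformally into paths and cycles. The cycles have cost zero, since both flows are optimal, so we may remove them from $x$. The paths carry total flow at most $\norm{b-b'}_1$. Hence some optimal flow for $b$ is positive on all abundant arcs, and every optimal $y$ has $y_w-y_v=D_{vw}$ on them.

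For each arc $(v,w)$ in a spanning forest of the abundant arcs, add the arc $(w,v)$ with cost $-D_{vw}$. This fixes the differences of $y$ within each tree. Then move the total supply of each tree to one of its vertices, which changes the dual objective by a constant. The set of optimal dual solutions is unchanged.

\emph{Total size of the phases.} Only non-abundant arcs cross between trees. So the new supplies are at most $2N^3u+2Nu\le3N^{-7}\norm b_\infty$ in absolute value. After one more phase they are at most $9N^{-14}\norm b_\infty<u$. An active vertex therefore lies in a nontrivial tree in this phase or the next.

A tree with $k\ge2$ vertices reduces the support of $b$ by at least $k-1\ge k/2$, and the support never grows. So the numbers of active vertices sum to at most $4N$ over all phases, and at most $N$ arcs are added. All calls to Theorem~\ref{thm:main}, each repeated $O(\log n)$ times, take $\Ot(n^2)$ time in total. So does the rounding.

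\emph{Maintaining distances.} We store the full distance matrix $D^0$ from the last \emph{rebuild}. Initially this is the matrix of arc costs. We also store a set $Z$ of at most $z$ vertices, containing the ends of all arcs added since then, together with the current distances on $Z\times Z$.

Adding a vertex $v$ to $Z$ takes $O(z^2)$ time, using $D_{vw}=\min_{i\in Z}(D^0_{vi}+D_{iw})$ for $w\in Z$ and the symmetric formula. Adding an arc inside $Z$ also takes $O(z^2)$ time. A rebuild computes
\[
D_{vw}=\min\Big\{D^0_{vw},\ \min_{i,j\in Z}\big(D^0_{vi}+D_{ij}+D^0_{jw}\big)\Big\}
\]
for all $v,w$, using $O((n/z)^2)$ products of size $z$, and then empties $Z$.

A phase with at most $z/2$ active vertices adds them to $Z$, rebuilding first if they do not fit. A larger phase begins with a rebuild and reads its costs from $D^0$. New arcs and their ends are added one arc at a time, with a rebuild whenever the ends do not fit. There are $O(n)$ additions and $O(n/z)$ rebuilds, which gives the stated time.

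\emph{Recovering a plan.} Let $y$ be the optimal dual solution, and call an edge \emph{tight} if $y_j-y_i=C_{ij}$. The optimal plans are exactly the plans supported on tight edges. Number the $n^2$ edges with the tight ones first, give the $k$-th edge cost $2^k$, and run the procedure again.

An optimal plan for the new costs uses only tight edges. Otherwise, its difference from a plan on tight edges would contain a cycle that decreases flow on a non-tight edge and increases flow only on tight edges, and this cycle has negative cost. Moreover, no cycle has alternating sum zero under the new costs. So the edges on which the second dual solution holds with equality form a forest. The plan is supported on this forest, and we recover it from the marginals by removing leaves.
\end{proof}

It remains to supply the min-plus algorithm.

\begin{theorem}[See \cite{AV}]\label{thm:minplus}
The min-plus product of two real $z\times z$ matrices can be computed by a Las Vegas algorithm in expected time $O(z^{2.998})$.
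\end{theorem}

If $\mathcal T(z)=\Ot(z^{3-\gamma})$, then taking $z\approx n^{2/(2+\gamma)}$ in Theorem~\ref{thm:general} gives time $\Ot(n^{3-2\gamma/(2+\gamma)})$. Theorem~\ref{thm:minplus} provides $\gamma=0.002$.

\begin{corollary}\label{cor:general}
With high probability, \eqref{eq:OT} can be solved exactly, for arbitrary real costs and marginals, in $O(n^{2.9981})$ time.
\end{corollary}

Any improvement to Theorem~\ref{thm:minplus}, such as the one in \cite{EZ}, lowers this exponent through the same formula. The earlier algorithm of Williams \cite{Wil}, used with $z=\lceil\sqrt n\rceil$, already gives time $n^3/2^{\Omega(\sqrt{\log n})}$.

\end{document}
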